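\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bD}{\mathbf D}
\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\gB}{\mathfrak B}
\newcommand{\gS}{\mathfrak S}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gp}{\mathfrak p}
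\newcommand{\gq}{\mathfrak q}
\newcommand{\Cech}{\check{\mathrm C}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kos}{Kos}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\demo}{\noindent {\sc Proof.}\;}

\begin{document}
\title[Secant varieties of K3 surfaces]
{On the secant varieties of a general K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parbox{11.8cm}{\small
{\sc Abstract:} Let $X \subseteq \PP^g$ be a general K3 surface of genus $g$, and let
$\sigma_n(X)$ be its $n$-th secant variety. We determine all the graded Betti numbers of
$\sigma_n(X)$ for $g \ge 5n-2$. In this range the variety is projectively normal and
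arithmetically Cohen--Macaulay, and it has property $N_{n+1,p}$ exactly when $g \ge 5n+2p-2$.
The case $n=1$ is Voisin's theorem. The proof degenerates $X$ to the tangent developable of the
rational normal curve, where the syzygies are governed by the first transvectant of binary forms.}

\bigskip

\section{Introduction}
\subsection{}
Voisin's proof of the generic case of Green's conjecture \cite{Voisin1,Voisin2} gives the
Betti numbers of a general K3 surface $X \subseteq \PP^g$. The answer is as simple as it could
be: no degree occurs at two different places in the minimal resolution, so that the whole
table can be read off the Hilbert function.

Now $X$ is the first member of the chain
$\sigma_1(X) \subseteq \sigma_2(X) \subseteq \dots$ of its secant varieties, and one may ask
for the resolutions of the others. We will show that they have the same property, and find
their Betti numbers in closed form. The precise statements are in~\S\ref{section.results}.

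We work over $\CC$. The background on K3 surfaces may be found in \cite{Huybrechts}, and that
on Koszul complexes and Bott's theorem in \cite{Weyman}.

\subsection{Secant varieties}
By a K3 surface of genus $g \ge 3$ we mean a smooth K3 surface embedded in $\PP^g$ by the
complete linear system of a primitive line bundle of degree $2g-2$. These surfaces form an
irreducible subset of the Hilbert scheme (see~\cite[Ch.~6]{Huybrechts}), whose closure will be
denoted by $\cH_g$. The word `general' refers to a dense open subset of $\cH_g$.

For a variety $X \subseteq \PP^g$, let $\sigma_n(X)$ be the closure of the union of the linear
spaces spanned by $n$ points of $X$. If $R$ is the coordinate ring of $\PP^g$, then the
coordinate ring of $\sigma_n(X)$ has a minimal resolution with terms
\[ F_i = \bigoplus_j \, R(-j)^{\beta_{i,j}}. \]
For $p \ge 1$, the variety $\sigma_n(X)$ is said to have property $N_{n+1,p}$ if
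$\beta_{i,j}=0$ whenever $1 \le i \le p$ and $j \neq i+n$. That is to say, its ideal is
generated in degree $n+1$, and the next $p-1$ maps in the resolution are linear.

\subsection{Earlier work}
The secant varieties of a rational normal curve are resolved by Eagon--Northcott complexes,
and those of an elliptic normal curve are treated in \cite{BH,Fisher}. For any curve of large
degree, Ein, Niu and Park \cite{ENP} proved projective normality, the Cohen--Macaulay property
and $N_{n+1,p}$, and the shape of the Betti table was found in~\cite{CKP}. The problem of
extending such results to higher dimensions is posed in \cite[Problem~6.3]{ENP}; see also
Eisenbud's question in \cite[Question~1.5]{BGL}.

For surfaces, Choi, Lacini, Park and Sheridan \cite{CLPS} gave an asymptotic answer. If the
surface and the integers $n,p$ are fixed, and the line bundle is sufficiently positive, then
$\sigma_n$ is projectively normal and has property $N_{n+1,p}$; it is arithmetically
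Cohen--Macaulay if the surface is regular. Effective results for $\sigma_2$ and $\sigma_3$ are
due to Choi and Park \cite{CP}, and for the syzygies of $\sigma_2$ to Lacini \cite{Lacini}.
These theorems on syzygies concern the linear part of the resolution. Moreover, an asymptotic
statement gives no information on the generator of the Picard group, which is the line bundle
considered here.

\subsection{The tangent developable} \label{section.T}
Let $S_m$ be the space of binary forms of order $m$, which we write as polynomials of degree
at most $m$ in one variable. It is an irreducible representation of $SL_2$. Put
\[ R = \Sym S_g = \CC[a_0,\dots,a_g], \qquad \Aff = \Spec R = S_g^*, \]
where $a_k$ stands for $y^k \in S_g$. For an effective divisor $D$ on $\PP^1$ of degree at most
$g+1$, let $\langle D \rangle \subseteq \Aff$ be the annihilator of the forms vanishing on $D$.
It has dimension $\deg D$, and a dimension count shows that
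\begin{equation} \label{spans}
\langle D \rangle \cap \langle D' \rangle = \langle \min(D,D') \rangle, \quad
\text{if $\deg \max(D,D') \le g+1$.}
\end{equation}
For $x \in \CC$, a basis of $\langle k \, x \rangle$ is given by the functionals
$\delta_x^{(l)}: f \mapsto f^{(l)}(x)$ for $0 \le l < k$. As $x$ runs over $\PP^1$, the spaces
$\langle x \rangle$ trace out the rational normal curve $C \subseteq \PP^g$, and the spaces
$\langle 2x \rangle$ sweep out its tangent developable $T$.

\subsection{A summary of results} \label{section.results}
Fix integers $n \ge 1$ and $g \ge 5n-2$ for the rest of the paper, and let
\[ h = g-2n+2, \qquad c = g-3n+1. \]
The hypothesis on $g$ says that $h \ge 3n$. For $j$ in one of the following three ranges,
define $i(j)$ as shown:
\begin{equation} \label{ranges}
\begin{array}{lll}
\text{(A)} \quad & n+1 \le j \le h/2, \qquad & i(j) = j-n, \\
\text{(B)} & (h+n)/2 < j < h, \qquad & i(j) = j-2n, \\
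\text{(C)} & h < j \le h+n, & i(j) = j-2n-1.
\end{array} \end{equation}
In each case, let
\begin{equation} \label{formula.b}
b_j = \left| \, \frac{h-j}{j} \, \binom{h+n-2j}{n} \binom{h-1}{j-n-1} \right|,
\end{equation}
where $\binom{z}{n} = z(z-1) \cdots (z-n+1)/n!$ for any integer $z$. Let $\gB(g,n)$ denote the
Betti table whose only nonzero entries are $\beta_{0,0}=1$ and $\beta_{i(j),j} = b_j$.
For instance, here is $\gB(12,2)$, with $\beta_{i,j}$ in column $i$ and row $j-i$.
\[ \begin{array}{c|cccccccc}
  & 0 & 1 & 2 & 3 & 4 & 5 & 6 & 7 \\ \hline
0 & 1 & . & . & . & . & . & . & . \\
1 & . & . & . & . & . & . & . & . \\
2 & . & 35 & 81 & 36 & . & . & . & . \\
3 & . & . & . & . & . & . & . & . \\
4 & . & . & . & 162 & 315 & 196 & . & . \\
5 & . & . & . & . & . & . & 45 & 13
\end{array} \]

\begin{Theorem} \sl \label{theorem.K3}
Let $X$ be a general K3 surface of genus $g \ge 5n-2$. Then $\sigma_n(X)$ is projectively
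normal and arithmetically Cohen--Macaulay of dimension $3n-1$, and its Betti table is
$\gB(g,n)$.
\end{Theorem}

\noindent The proof will be completed in~\S\ref{section.limit}.

\begin{Corollary} \sl \label{corollary.Np}
Let $X$ be as above, and $p \ge 1$.
\begin{enumerate}
\item[(i)] The variety $\sigma_n(X)$ has property $N_{n+1,p}$ if and only if $g \ge 5n+2p-2$.
\item[(ii)] We have $\beta_{p,p+n} \neq 0$ if and only if $g \ge 4n+2p-2$.
\item[(iii)] The coordinate ring of $\sigma_n(X)$ has regularity $2n+1$.
\end{enumerate}
\end{Corollary}
\demo Parts (ii) and (iii) are immediate from~(\ref{ranges}). Let $e = g-5n+2$. The least
value of $i(j)$ in range (B) is $\lfloor e/2 \rfloor+1$, and in range (C) it is $e+n$, which is
no smaller. Range (B) is empty only for $(g,n)=(3,1)$, and then the two numbers agree. This
gives (i). \qed

\medskip

Theorem~\ref{theorem.K3} will be deduced from the corresponding statement for $T$, which is
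proved in \S\ref{section.bundle} and \S\ref{section.syzygies}.

\begin{Theorem} \sl \label{theorem.T}
For $g \ge 5n-2$, the variety $\sigma_n(T)$ is arithmetically Cohen--Macaulay of dimension
$3n-1$, and its Betti table is $\gB(g,n)$.
\end{Theorem}

The idea of using $T$ in place of a K3 surface goes back to O'Grady and to Buchweitz and
Schreyer (see the survey~\cite{EL}). The case $n=1$ of Theorem~\ref{theorem.T} is due to
Aprodu, Farkas, Papadima, Raicu and Weyman \cite{AFPRW}, and we follow them in using Hermite
reciprocity and the Jacobian of binary forms. Other proofs for $n=1$ are given in
\cite{Kemeny,Park}, and equations for secant varieties of tangent varieties are studied
in~\cite{Choe}. Two further steps are needed for $n \ge 2$. The first is to identify the
syzygies of $\sigma_n(T)$ with the cohomology of the $n$-th exterior power of a Tango bundle.
The second is to show that the secant varieties stay flat when $X$ degenerates to $T$.

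The degeneration does not tell us which surfaces are general. It seems reasonable to expect
the following, which is not proved here.
\begin{Conjecture} \sl
The conclusion of Theorem~\ref{theorem.K3} holds for every K3 surface of genus $g \ge 5n-2$
and Picard number one.
\end{Conjecture}

\section{The bundle of the first transvectant} \label{section.bundle}
\subsection{}
Let $j \ge 1$, and let $\PP^j$ be the space of nonzero forms
$G(x) = c_0 \, x^j + \dots + c_j$ up to scalars. The first transvectant (or Jacobian) with $G$
is, up to a constant, the map
\[ S_j \lra S_{2j-2}, \qquad H \longmapsto G' H - G H'. \]
Its kernel is spanned by $G$, since the vanishing of the right-hand side means that $H/G$ is
constant. Hence there is an exact sequence of vector bundles
\begin{equation} \label{seq.E}
0 \ra \OO(-2) \ra S_j \otimes \OO(-1) \ra S_{2j-2} \otimes \OO \ra \cE \ra 0
\end{equation}
on $\PP^j$, where $\cE$ has rank $j-1$ and determinant $\OO(j-1)$. This is the
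$SL_2$-equivariant instance of Tango's construction (see \cite{Cascini,Tango}). Letting
$\cM = \cE^*(-2)$ and dualising, we get
\begin{equation} \label{seq.M}
0 \ra \cM \ra S_{2j-2}^* \otimes \OO(-2) \ra S_j^* \otimes \OO(-1) \ra \OO \ra 0.
\end{equation}

\subsection{}
The next proposition says that all exterior powers of $\cE$ are supernatural in the sense
of~\cite{ES}.
\begin{Proposition} \sl \label{prop.tango}
Let $j \ge 2$, and let $r,s \ge 0$ be integers such that $r+s=j-1$. Then
$H^q(\PP^j,(\wedge^s \cE)(u))$ vanishes, except possibly in the following cases:
\[ \begin{array}{llll}
q=0, & u \ge 0; \qquad & q=r, & -j<u<-r; \\
q=j, & u \le -2j; \qquad & q=r+1, & -j-r \le u<-j.
\end{array} \]
Moreover,
\begin{equation} \label{formula.chi}
\chi((\wedge^s \cE)(u)) = \frac{1}{j!} \binom{j-1}{r} \, (u+j) \,
\prod_{l=1}^r (u+l) \prod_{l=j+r+1}^{2j-1} (u+l).
\end{equation}
\end{Proposition}
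\demo Let $\cQ = (S_j \otimes \OO)/\OO(-1)$. By~(\ref{seq.E}), $\cE$ is the quotient of
$S_{2j-2} \otimes \OO$ by the subbundle $\cQ(-1)$. Hence $(\wedge^s \cE)(u)$ has a left
resolution whose $k$-th term is
\[ \wedge^{s-k} S_{2j-2} \otimes (\Sym^k \cQ)(u-k), \qquad 0 \le k \le s. \]
By Bott's theorem, the only nonzero cohomology of $(\Sym^k \cQ)(u-k)$ is $H^0$ for $u \ge k$,
$H^{j-1}$ for $-j<u \le k-j$, and $H^j$ for $u<-j$. The hypercohomology spectral sequence now
shows that if $H^q((\wedge^s \cE)(u)) \neq 0$, then one of the following holds:
\begin{enumerate}
\item[(a)] $u \ge 0$ and $q=0$,
\item[(b)] $-j<u<-r$ and $q \ge r$,
\item[(c)] $u<-j$ and $q \ge r+1$.
\end{enumerate}
Since $(\wedge^s \cE)^* \simeq (\wedge^r \cE)(1-j)$, this group is Serre dual to
$H^{j-q}((\wedge^r \cE)(u'))$, where $u'=-2j-u$. Apply the same trichotomy to the dual group,
with $r$ and $s$ interchanged.

In case (b) we have $u'<-j$, hence $j-q \ge s+1$, and so $q=r$. In case (c) we have $u'>-j$.
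Then either $u' \ge 0$ and $q=j$, or else $u'<-s$ and $j-q \ge s$. The latter alternative gives
$u \ge -j-r$ and $q=r+1$. This proves the first assertion.

There remain exactly $j$ integers $u$ which lie in none of the four ranges, and they must be
roots of the Euler characteristic. Since that is a polynomial in $u$ of degree $j$ with leading
coefficient $\binom{j-1}{r}/j!$, we get~(\ref{formula.chi}). \qed

\subsection{} \label{section.numbers}
We shall need the numbers
\begin{equation} \label{def.gamma}
\gamma_{i,j} = \dim H^{j-n-i}(\PP^j, (\wedge^n \cM)(g+1-j)), \qquad j \ge 1.
\end{equation}
They vanish for $j \le n$, because $\cM$ has rank $j-1$. For $j>n$, we have
\[ (\wedge^n \cM)(g+1-j) \simeq (\wedge^{j-1-n} \cE)(h-2j). \]
Apply the proposition with $r=n$ and $u=h-2j$. The case $u \le -2j$ does not occur, and the
cases $q=0,n,n+1$ respectively give the ranges (A), (B), (C) of~(\ref{ranges}). The two
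products in~(\ref{formula.chi}) are equal to
\[ n! \, \binom{h+n-2j}{n} \quad \text{and} \quad (j-n-1)! \, \binom{h-1}{j-n-1}. \]
It follows that $\gamma_{i(j),j}=b_j$ for $j$ in these ranges, and that all other
$\gamma_{i,j}$ are zero.

Since $h \ge 3n$, we have $j>2n$ in range (B), and $j>3n$ in range (C). Hence
\begin{equation} \label{bounds.i}
1 \le i(j) \le h-n-1 = c
\end{equation}
in all three ranges, and the upper bound is attained only for $j=h+n$. (If we had $g=5n-3$ and
$n \ge 2$, then $j=2n$ would lie in range (B) with $i(j)=0$. Thus the formula for the Betti
table cannot be extended to this value of $g$.)

\section{Syzygies of $\sigma_n(T)$} \label{section.syzygies}
\subsection{} \label{section.YWZ}
Regard $\PP^n$ as the space of effective divisors $D$ of degree $n$ on $\PP^1$. Let
$Y \subseteq \PP^n \times \Aff$ be the vector bundle with fibres $\langle 2D \rangle$. It is
smooth of dimension $3n$, and the projection $\pi: Y \ra \Aff$ is proper. Its image $W$ is the
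affine cone over $\sigma_n(T)$. Let
\[ Z = \bigcup_{x_1,\dots,x_n \in \PP^1} \langle x_1 + 2x_2 + \dots + 2x_n \rangle, \]
which is an irreducible closed subset of $W$ of dimension at most $3n-1$.

\begin{Proposition} \sl \label{prop.complex}
There is a minimal complex $F_\bullet$ of graded free $R$-modules, with Betti table
$\gB(g,n)$, such that
\begin{enumerate}
\item[(i)] all of its homology is supported on $W$, and
\item[(ii)] over $\Aff \setminus Z$, the sheaf associated to $H_0(F_\bullet)$ is isomorphic
to $\pi_* \OO_Y$.
\end{enumerate}
\end{Proposition}
The proof occupies \S\S\ref{section.derham}--\ref{section.residue}. The usual method of Kempf
and Weyman \cite[Ch.~5]{Weyman} would only give information about the normalisation of $W$.
For $n=1$, the remedy is that a function on the normalisation descends to $T$ when a certain
derivative of it vanishes along $C$ (cf.~\cite{AFPRW,EL}). This suggests combining the Koszul
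complex with a de Rham complex.

\subsection{A Koszul--de Rham complex} \label{section.derham}
Let $m$ be either $n$ or $n-1$, and let $P = (\PP^1)^m$ with coordinates $x_1,\dots,x_m$. For
$I \subseteq \{1,\dots,m\}$, let $\xi_I \subseteq S_g \otimes \OO_P$ be the subbundle of forms
which vanish on the divisor
\[ D_I = \sum_{k \in I} x_k + \sum_{k \notin I} 2 \, x_k. \]
Write $\Omega_P^\bullet = \bigoplus_I \omega_I$, where the line bundle $\omega_I$ is locally
generated by $\bigwedge_{k \in I} dx_k$. Let $\Kos$ be the Koszul complex on the variables of
$R$, with $\wedge^j S_g \otimes R(-j)$ in cohomological degree $-j$. Define
\[ \cK_m = \bigoplus_{I,j} \; \omega_I \otimes \wedge^j \xi_I \otimes R(-j) \;
\subseteq \; \Omega_P^\bullet \otimes_\CC \Kos. \]
This is a subcomplex. It is clearly stable under the Koszul differential. If $k \notin I$, then
a local section of $\xi_I$ and its derivative with respect to $x_k$ are both sections of
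$\xi_{I \cup \{k\}}$. By the Leibniz rule the same is true of exterior powers, hence $\cK_m$ is
also stable under the de Rham differential. Both differentials are $R$-linear.

Cover $\PP^1$ by $U_0 = \Spec \CC[x]$ and $U_\infty = \Spec \CC[x^{-1}]$. For a complex of
sheaves on $P$, let $\Cech(-)$ denote the total complex obtained by forming the \v{C}ech
complex of this cover in each of the $m$ factors. All the open sets involved are affine, so
$\Cech$ is exact on quasi-coherent sheaves and computes their cohomology.

The complex $\Theta = \Cech(\Omega^\bullet_{\PP^1})$ lies in degrees $0,1,2$, and computes the
de Rham cohomology of $\PP^1$. The residue at $x=0$ on $\Theta^2 = \CC[x,x^{-1}] \, dx$ defines
a morphism of complexes
\[ \rho: \Theta \lra \CC[-2], \]
which is an isomorphism on $H^2$. Now $\Cech(\cK_m)$ is a subcomplex of
$\Theta^{\otimes m} \otimes \Kos$. It is stable under the symmetric group $\gS_m$, which
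permutes the factors $\Theta$ with the usual sign rule. Let
\[ \bD_m = \Cech(\cK_m)^{\gS_m}. \]

If $n \in I$, then the bundle $\xi_I$ on $(\PP^1)^n$ is contained in the pullback of the bundle
$\xi_{I \setminus \{n\}}$ on $(\PP^1)^{n-1}$. Hence applying $\rho$ to the last factor carries
$\Cech(\cK_n)$ into $\Cech(\cK_{n-1})[-2]$. This map commutes with $\gS_{n-1}$, and we may
define
\[ \bE = \Cone \, (\bD_n \lra \bD_{n-1}[-2]) \, [-1]. \]
It is a bounded complex of graded free $R$-modules (of infinite rank), with generators in
degrees $0 \le j \le g+1$. By the graded Nakayama lemma, such a complex is the direct sum of a
contractible complex and a minimal one. Let $F_\bullet$ be the minimal one, so that
\begin{equation} \label{minimal}
F_i = \bigoplus_j \; H^{-i}(\bE \otimes_R \CC)_j \otimes R(-j).
\end{equation}

\subsection{The support}
Let $Y_I \subseteq P \times \Aff$ be the vector bundle with fibres $\langle D_I \rangle$. For
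fixed $I$, the terms $\omega_I \otimes \wedge^j \xi_I \otimes R(-j)$ form the Koszul resolution
of $\omega_I \otimes \OO_{Y_I}$. Hence the filtration by $|I|$ gives a spectral sequence of
$R$-modules
\[ E_1^{a,b} = \bigoplus_{|I|=a} H^b(Y_I,\omega_I \otimes \OO_{Y_I}) \; \Rightarrow \;
H^{a+b}(\Cech(\cK_m)). \]
Each summand is supported on the image of $Y_I$ in $\Aff$. This image is $W$ if $m=n$ and
$I=\emptyset$, and it is contained in $Z$ in all other cases. This proves (i). It also shows
that, after inverting any function which vanishes on $Z$, the module $H^0(\bE)$ becomes
isomorphic to $H^0(Y_\emptyset,\OO)^{\gS_n}$ (with $m=n$). Since $Y_\emptyset$ is the pullback
of $Y$ by the quotient map $(\PP^1)^n \ra \PP^n$, the latter is $H^0(Y,\OO_Y)$. This proves
(ii).

\subsection{Hermite reciprocity}
It remains to calculate~(\ref{minimal}). The Koszul differential vanishes after tensoring with
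$\CC$, so the part of $\Cech(\cK_m) \otimes_R \CC$ of internal degree $j$ is
\begin{equation} \label{degree.j}
\Cech \Big( \bigoplus_I \, \omega_I \otimes \wedge^j \xi_I \Big) \, [j].
\end{equation}

We will use two formal properties of symmetric powers of complexes. Let $L$ be a bounded
complex of free modules over a $\CC$-algebra $B$, and identify $\Sym^n L$ with
$(L^{\otimes n})^{\gS_n}$. First, $\Sym^n$ preserves quasi-isomorphisms of such complexes, since
tensor powers and invariants do so. Secondly, given a morphism $\rho: L \ra B[-2]$, let
$\overline L = \Cone(\rho)[-1]$. It is obtained from $L$ by adjoining one generator in degree
$3$, whose square in the symmetric algebra is zero. Therefore
\begin{equation} \label{sym.cone}
\Sym^n \overline L \simeq \Cone \, (\Sym^n L \lra \Sym^{n-1} L \, [-2]) \, [-1],
\end{equation}
where the map is a nonzero multiple of $1 \otimes \dots \otimes 1 \otimes \rho$.

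For $j=0$, this shows that $(\bE \otimes_R \CC)_0 \simeq \Sym^n \overline\Theta$. Since
$\overline\Theta$ is quasi-isomorphic to $\CC$, we get a single generator in $F_0$.

Now let $1 \le j \le g+1$, and let $B = \CC[c_0,\dots,c_j]$ be the coordinate ring of $\PP^j$.
The space $\wedge^j S_e$ consists of the alternating polynomials in $y_1,\dots,y_j$ of degree
at most $e$ in each variable. Divide by the Vandermonde determinant, and express the resulting
symmetric polynomial in terms of the coefficients of $G(x) = \prod_l (x-y_l)$. This gives the
Hermite isomorphism
\[ \wedge^j S_e \simeq B_{e+1-j}. \]
Under it, the $j$-th exterior power of multiplication by $x-y$ becomes multiplication by
$G(x) \in B_1$. Write $t=g+1-j$. Then $\wedge^j \xi_I \subseteq B_t \otimes \OO_P$ is the
degree $t$ part of the ideal generated by
\[ \prod_{k \in I} G(x_k) \, \prod_{k \notin I} G(x_k)^2, \]
where $G(x)$ is to be replaced by $x^{-j} G(x)$ over $U_\infty$.

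Let $\ga \subseteq B \otimes \OO_{\PP^1}$ be the sheaf of ideals generated by $G(x)$, with the
same convention, and let
\[ \bG = \Cech \, (\ga^2 \stackrel{d}{\lra} \ga \otimes \Omega^1_{\PP^1}) \; \subseteq \;
\Theta \otimes B. \]
This is a complex of graded free $B$-modules, equipped with $\rho: \bG \ra B[-2]$.
Multiplication embeds its $m$-th tensor power over $B$ into $\Theta^{\otimes m} \otimes B$. By
the preceding paragraph, the degree $t$ part of the image, shifted by $j$, is
precisely~(\ref{degree.j}). This identification respects $\gS_m$ and $\rho$, hence
(\ref{sym.cone}) gives
\begin{equation} \label{E.sym}
(\bE \otimes_R \CC)_j \simeq (\Sym^n \overline \bG)_t \, [j].
\end{equation}

\subsection{} \label{section.residue}
The sheaves
\[ \ga^2 \simeq B(-2) \otimes \OO_{\PP^1}(-2j), \qquad
\ga \otimes \Omega^1_{\PP^1} \simeq B(-1) \otimes \Omega^1_{\PP^1}(-j) \]
have no global sections. Their first cohomology groups are respectively
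$S_{2j-2}^* \otimes B(-2)$ and $S_j^* \otimes B(-1)$. Explicitly, for $f \in B[x,x^{-1}]$, the
class of $G^2 f$ or of $G f \, dx$ is the functional $H \mapsto \Res (f H \, dx)$. Thus
$\overline \bG$ is quasi-isomorphic to a complex
\begin{equation} \label{three.terms}
S_{2j-2}^* \otimes B(-2) \lra S_j^* \otimes B(-1) \lra B
\end{equation}
in degrees $1,2,3$. The second map sends $G f \, dx$ to its residue, so it is evaluation on $G$.
As to the first, we have $d(G^2 f) = G \, (2 G' f + G f') \, dx$, and integration by parts gives
\[ \Res \, (2 G' f + G f') \, H \, dx = \Res \, f \, (G' H - G H') \, dx. \]
Hence it is the transpose of the first transvectant. In other words, the sheafification of
(\ref{three.terms}) is the resolution~(\ref{seq.M}) of $\cM$, shifted by one place.

It follows that the $n$-th symmetric power of (\ref{three.terms}) sheafifies to a complex which
is quasi-isomorphic to $\Sym^n(\cM[-1]) = (\wedge^n \cM)[-n]$. After twisting by $t$, its terms
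are sums of line bundles $\OO(e)$ with $e \ge t-2n \ge -j$. These have no higher cohomology on
$\PP^j$, so the complex of global sections computes the cohomology of $(\wedge^n \cM)(t)$.
Together with~(\ref{E.sym}), this gives
\[ H^{-i}(\bE \otimes_R \CC)_j \simeq H^{j-i-n}(\PP^j,(\wedge^n \cM)(t)). \]
The dimension of this space is the number $\gamma_{i,j}$ calculated in~\S\ref{section.numbers}.
Proposition~\ref{prop.complex} is proved. \qed

\subsection{Proof of Theorem~\ref{theorem.T}}
By~(\ref{bounds.i}), the complex $F_\bullet$ has the form
\[ 0 \ra F_c \ra \dots \ra F_1 \ra R. \]
Its homology is supported on $W$, which has codimension at least $g+1-3n=c$. The acyclicity
lemma \cite[Lemme~1.8]{PS} says that a complex of finite free modules of length $c$ over a
local ring of depth at least $c$ is acyclic, provided that its higher homology has finite
length. If $F_\bullet$ had any higher homology, we should get a contradiction by localising at
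a minimal prime of its support.

Hence $F_\bullet$ is the minimal resolution of $R/J$ for some proper ideal $J$, and $R/J$ has
depth $3n$. Since it is supported on the irreducible set $W$ of dimension at most $3n$, it is
Cohen--Macaulay, its support is $W$, and $\dim W = 3n$. Taking annihilators in
Proposition~\ref{prop.complex}(ii), we see that $J$ agrees with the prime ideal of $W$ away
from $Z$. As $R/J$ has no embedded primes, the two ideals are equal. \qed

\subsection{}
We record some consequences for later use. Choose distinct points $x_1,\dots,x_n \in \CC$, and
let
\begin{equation} \label{point.z}
z = \delta_{x_1} + \delta'_{x_2} + \dots + \delta'_{x_n} \in Z.
\end{equation}
\begin{Lemma} \sl \label{lemma.W}
The variety $W \setminus Z$ is normal, the completed local ring of $W$ at $z$ is a domain, and
\[ \deg \sigma_n(T) = 2^n \binom{g-2n+1}{n}. \]
\end{Lemma}
\demo Away from $Z$, the $\OO_W$-algebra $\pi_* \OO_Y$ is a cyclic module, hence it is equal to
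$\OO_W$. Thus $W \setminus Z$ is normal, and $\pi: Y \ra W$ is birational. The quotient of the
trivial bundle $S_g^* \otimes \OO_{\PP^n}$ by $Y$ is $S_{g-2n}^* \otimes \OO_{\PP^n}(2)$. The
degree of $\sigma_n(T)$ is the $n$-th Chern number of this quotient, which is as stated.

The vector $z$ lies in the span of $x_1+2x_2+\dots+2x_n$, but not in that of any smaller
divisor. If $z \in \langle 2D \rangle$, then (\ref{spans}) applies because $4n-1 \le g+1$, and
it forces $D = x_1+\dots+x_n$. Hence $\pi^{-1}(z)$ is a single point, and so the normalisation
of $W$ has only one point above $z$. It follows that $W$ is analytically irreducible at $z$.
\qed

\section{Smoothing the tangent developable} \label{section.smoothing}
\subsection{}
The surface $T$ is commonly regarded as a degenerate K3 surface. Since we need to know that it
lies in the particular component $\cH_g$, we include a proof.
\begin{Proposition} \sl \label{prop.smoothing}
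For $g \ge 3$, the point $[T]$ belongs to $\cH_g$.
\end{Proposition}

By the case $n=1$ of Theorem~\ref{theorem.T}, the surface $T$ is arithmetically
Cohen--Macaulay, and its resolution ends with $R(-g-1)$. Hence $\omega_T \simeq \OO_T$, and
$H^1(\OO_T(k))=0$ for all $k$.

\subsection{Flat families of cones} \label{section.cones}
Henceforth $\Delta$ denotes a smooth irreducible affine curve with a point $0$, whose ideal is
generated by a function $\tau$. We will shrink $\Delta$ around $0$ whenever necessary.

\begin{Lemma} \sl \label{lemma.flat}
Let $\cA$ be a graded quotient of $R \otimes \OO(\Delta)$ which is flat over $\Delta$. If its
fibre at $0$ has Betti table $\gB(g,n)$, then so do the nearby fibres.
\end{Lemma}
\demo By flatness, the minimal resolution of $\cA/\tau\cA$ lifts to a graded free resolution of
$\cA$ over a neighbourhood of $0$, and this restricts to a resolution of every fibre. No degree
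$j$ occurs in two different terms, so each restriction is minimal. \qed

\medskip

Let $\cX \subseteq \PP^g \times \Delta$ be a flat family with $\cX_0 = T$. Its affine cone
$\widehat\cX \subseteq \Aff \times \Delta$ is flat over $\Delta$. The value at $k$ of the Hilbert
function of its generic fibre is at most $h^0(\OO_T(k))$ by semicontinuity, and this is the
value of the Hilbert function of the reduced cone $\widehat T$. Since the special fibre contains
$\widehat T$, we have an equality of schemes
\begin{equation} \label{cone.T}
\widehat\cX_0 = \widehat T.
\end{equation}
In particular, the nearby surfaces $\cX_t$ have Betti table $\gB(g,1)$.

\subsection{Local equations} \label{section.local}
The part of $T$ on which $a_0 \neq 0$ is parametrised by $\delta_x + \mu \, \delta'_x$. Let
$s = x+\mu$. This functional takes the value $(1-l)(-\mu)^l$ on $(y-s)^l$, hence
\begin{equation} \label{chart}
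\frac{a_k}{a_0} = \sum_{l=0}^k \, \binom{k}{l} \, (1-l) \, (-\mu)^l \, s^{k-l}.
\end{equation}
Thus the coordinate ring of this open set is
\[ \CC[s,\mu^2,\mu^3] = \CC[s,v,w]/(w^2-v^3). \]
Its $SL_2$-translates cover $T$. Hence $T$ is a local complete intersection, with a cuspidal
edge along $C$. The complement $T \setminus C$ is smooth, and it is a single $SL_2$-orbit.

For $k \ge 4$, the function (\ref{chart}) lies in the square of the ideal $(s,v,w)$. It follows
that the Zariski tangent spaces to $\widehat T$ are
\begin{equation} \label{tangent.spaces}
\langle 4x \rangle \;\; \text{at $\delta_x$}, \qquad \text{and} \qquad
\langle 3x \rangle \;\; \text{at $\delta'_x$}.
\end{equation}
(The second space is three-dimensional, and it contains $\delta_x,\delta'_x,\delta''_x$.)

\subsection{Deformations}
Let $\cT^k = {\mathcal E}xt^k(\Omega^1_T,\OO_T)$, which vanishes for $k \ge 2$. In the chart
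above, $\cT^1$ is isomorphic to $\CC[s,v]/(v^2)$. Hence $\cT^1$ is an extension of the
equivariant line bundle $\cT^1 \otimes \OO_C$ on $C$ by another one. Their degrees can be read
off from the action of the diagonal torus, under which $s,v,w$ have weights $1,2,3$. The local
equation has weight $6$, so the generators of the two bundles have weights $-6$ and $-4$,
whereas the generator $\partial/\partial s$ of the tangent bundle of $C$ has weight $-1$.
Therefore the degrees are $12$ and $8$. In particular $H^1(\cT^1)=0$, and $H^0(\cT^1)$ maps onto
$H^0(\cT^1 \otimes \OO_C) \simeq S_{12}$.

We claim that $H^2(\cT^0)=0$. By duality, we must show that any morphism
$\phi: \cT^0 \ra \OO_T$ vanishes. Evaluating it on the vector fields of the group action, we get
a linear form $\mathfrak{sl}_2 \ra H^0(\OO_T) = \CC$. Every Cartan subalgebra fixes a point of
$T \setminus C$, and so lies in the kernel of this form. Hence the form is zero. Since
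$T \setminus C$ is an orbit, $\phi$ vanishes there, and thus $\phi=0$.

The local-to-global spectral sequence now shows that $\Ext^2(\Omega^1_T,\OO_T)=0$, and that
$\Ext^1(\Omega^1_T,\OO_T)$ maps onto $S_{12}$. Let $\cN$ be the normal bundle of $T$, and
$\cT_\PP$ the restriction to $T$ of the tangent bundle of $\PP^g$. The conormal sequence gives
an exact sequence
\[ H^0(\cN) \ra \Ext^1(\Omega^1_T,\OO_T) \stackrel{\kappa}{\lra} H^1(\cT_\PP) \ra H^1(\cN)
\ra 0. \]
By the Euler sequence, $H^1(\cT_\PP) \simeq H^2(\OO_T)$ is one-dimensional. The Serre dual of
$\kappa$ is the middle map in
\[ H^1(\Omega^1_{\PP^g}) \ra H^1(\Omega^1_{\PP^g}|_T) \ra H^1(\Omega^1_T) \ra H^1(\Omega^1_C), \]
and the composite sends the hyperplane class to $\deg C \neq 0$. Hence $\kappa$ is surjective and
$H^1(\cN)=0$, so that the Hilbert scheme is smooth at $[T]$. Moreover, the cokernel of the map
$H^0(\cN) \ra S_{12}$ has dimension at most one. Since $S_{12}$ is irreducible, this map is
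surjective.

\subsection{Proof of Proposition~\ref{prop.smoothing}}
Choose a flat family $\cX \ra \Delta$ with $\cX_0=T$, whose tangent vector maps to a form
$\varphi \in S_{12}$ with distinct roots. Near a point of $C$, it is defined by an equation
\[ \Psi = w^2 - v^3 + \tau \, \Phi(s,v,w,\tau) = 0, \]
where $\Phi(s,0,0,0)$ is a local expression for $\varphi$. At a singular point of a fibre with
$\tau \neq 0$, the equations $\Psi = \Psi_s = \Psi_v = \Psi_w = 0$ imply that
\[ \Phi_s = 0, \qquad \Phi - \tfrac{1}{3} \, v \, \Phi_v - \tfrac{1}{2} \, w \, \Phi_w = 0. \]
A limit of such points as $\tau \ra 0$ would be a double root of $\varphi$ on $C$. Hence the
nearby fibres $X = \cX_t$ are smooth for $t \neq 0$. By~\S\ref{section.cones} they have Betti
table $\gB(g,1)$, so they are linearly normal K3 surfaces of degree $2g-2$.

It remains to check that $\OO_X(1)$ is primitive. The nonvanishing theorem of Green and
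Lazarsfeld \cite[Appendix]{Green} says that if $\OO_X(1) = L_1 \otimes L_2$ with
$r_k = h^0(L_k)-1 \ge 1$, then $\beta_{j-1,j} \neq 0$ for $j=r_1+r_2$. Suppose that
$\OO_X(1) = A^{\otimes m}$, with $m \ge 2$ and $A^2=2e$, so that $g = m^2 e+1$. Taking $L_1=A$,
we get
\[ 2j = 2e \, (1+(m-1)^2) + 4 \ge m^2 e+4 > g. \]
But in $\gB(g,1)$ we have $\beta_{j-1,j}=0$ for $2j>g$, which is a contradiction. \qed

\section{The limit of the secant varieties} \label{section.limit}
In this section we prove Theorem~\ref{theorem.K3}. The main point is to show that the flat
limit of the cones over $\sigma_n(X)$ is $W$, with no additional or embedded components.

\subsection{}
We need two results on a K3 surface $X$ of genus $g$, with $L=\OO_X(1)$. If $X$ has Picard
number one and $L^2 \ge 4k$, then $L$ is $k$-very ample \cite[Theorem~1.1]{Knutsen}. Since
$2g-2 \ge 4(n-1)$, and $k$-very ampleness is an open condition, $L$ is $(n-1)$-very ample on a
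general $X$. In that case the tautological bundle $L^{[n]}$ on the Hilbert scheme $X^{[n]}$ is
generated by $H^0(L)$, and its projectivisation, which has dimension $3n-1$, maps onto
$\sigma_n(X)$. Secondly, by \cite[Theorem~1]{MOP},
\[ \int_{X^{[n]}} s_{2n}(L^{[n]}) = 2^n \binom{g-2n+1}{n}. \]
Comparing with Lemma~\ref{lemma.W}, we see that if $\sigma_n(X)$ has dimension $3n-1$, then
\begin{equation} \label{degree.bound}
\deg \sigma_n(X) \le \deg \sigma_n(T).
\end{equation}

\subsection{}
There is a dense open subset $\cH^\circ \subseteq \cH_g$ of K3 surfaces over which $L$ is
$(n-1)$-very ample, the Betti table of $\sigma_n(X)$ is constant, and $\sigma_n(X)$ is either
always or never projectively normal. It is enough to prove the theorem for one point of
$\cH^\circ$. By Proposition~\ref{prop.smoothing}, there is a flat family $\cX \ra \Delta$ with
$\cX_0=T$, whose other fibres belong to $\cH^\circ$.

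Let $\cV$ be the $n$-fold fibre product of $\widehat\cX$ over $\Delta$. It is flat over
$\Delta$ and integral of dimension $3n+1$, and $\cV_0 = \widehat T^{\, n}$ by~(\ref{cone.T}).
Addition of vectors gives a morphism
\[ \alpha: \cV \lra \Aff \times \Delta. \]
Let $\cW = \Spec \cA$ be the closure of its image, with the reduced structure. Then $\cA$ is a
graded domain, flat over $\Delta$. After shrinking $\Delta$, each fibre $\cW_t$ with $t \neq 0$
is the reduced cone over $\sigma_n(\cX_t)$.

The fibre $\cW_0$ contains $W$, and it has the same Hilbert function as $\cW_t$. Hence all the
fibres have dimension $3n$. Being a principal divisor in $\cW$, the set $\cW_0$ is
equidimensional. Now (\ref{degree.bound}) shows that $\cW_0$ is supported on $W$, and is
generically reduced. Let $\gp \subseteq \cA$ be the prime ideal of $W$, and let
$\Xi \subsetneq W$ be the support of $\gp/\tau\cA$, i.e., the nonreduced locus of $\cW_0$.

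\subsection{}
Hironaka's lemma \cite[Lemma~III.9.12]{Hartshorne} says that an irreducible and generically
reduced principal divisor on a variety is reduced at every point where its underlying variety
is normal. Hence $\Xi \subseteq Z$ by Lemma~\ref{lemma.W}. A separate argument is needed along
$Z$. Let $z$ be as in~(\ref{point.z}), and
\[ \tilde z = (\delta_{x_1},\delta'_{x_2},\dots,\delta'_{x_n}) \in \cV_0. \]

\begin{Lemma} \sl \label{lemma.etale}
The morphism $\alpha: \cV \ra \cW$ induces an isomorphism between the completed local rings at
$\tilde z$ and $z$.
\end{Lemma}
\demo By~(\ref{tangent.spaces}), the tangent space to $\cV_0$ at $\tilde z$ is
\[ \langle 4x_1 \rangle \oplus \langle 3x_2 \rangle \oplus \dots \oplus \langle 3x_n \rangle. \]
It injects into $\Aff$, because $3n+1 \le g+1$. Hence $\alpha$ is unramified at $\tilde z$, and
the completed local ring $O$ of $\cW$ at $z$ surjects onto that of $\cV$ at $\tilde z$. Both
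rings have dimension $3n+1$, so it suffices to show that $O$ is a domain.

As the completion of a local ring of a variety, $O$ is reduced and equidimensional. By
Lemma~\ref{lemma.W}, the ideal $\gq = \gp \, O$ is prime, and so it is the only minimal prime
over $\tau O$. Since $\cW_0$ is generically reduced, the nonzerodivisor $\tau$ generates the
maximal ideal of $O_\gq$. Thus $O_\gq$ is a discrete valuation ring.

Let $\mathfrak n$ be a minimal prime of $O$. The zero set of $(\mathfrak n,\tau)$ has dimension
at least $3n$. It is contained in that of $\gq$, which is irreducible of dimension $3n$. Hence
$\mathfrak n \subseteq \gq$. As $O_\gq$ is a domain, there is only one such $\mathfrak n$, and
the lemma follows. \qed

\medskip

Since $\cV_0$ is reduced, the lemma implies that $z \notin \Xi$. Thus $\Xi$ is a proper closed
subset of the irreducible set $Z$, and therefore has codimension at least two in $W$.

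\subsection{}
We now show that $\Xi$ is empty by a standard depth argument (cf.~\cite{Kollar}). Let
$\cA' = H^0(\cW \setminus \Xi, \OO_\cW)$. This ring is contained in the normalisation of $\cA$,
so it is a finite $\cA$-module, and $\cA'/\cA$ is annihilated by a power of $\tau$. Away from
$\Xi$ we have $\OO_\cW/\tau \OO_\cW = \OO_W$, which gives an injection
\[ \cA'/\tau\cA' \lra H^0(W \setminus \Xi, \OO_W) = \cA/\gp. \]
The last equality holds because $W$ is Cohen--Macaulay, and $\Xi$ has codimension at least two
in it. Since $\cA$ already surjects onto $\cA/\gp$, we get $\cA' = \cA + \tau\cA'$, and hence
$\cA'=\cA$. The injection then says that $\tau\cA = \gp$.

Thus $\cW_0=W$ as schemes. By Theorem~\ref{theorem.T} and Lemma~\ref{lemma.flat}, the nearby
varieties $\sigma_n(\cX_t)$ have Betti table $\gB(g,n)$. They have codimension $c$ and a
resolution of length $c$, so they are arithmetically Cohen--Macaulay.

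\subsection{}
It remains to prove that a general $\cW_t$ is normal. By Serre's criterion, it is enough to show
that it is nonsingular in codimension one. Consider the locus where $\cW \ra \Delta$ is not
smooth, and let $\Sigma$ be an irreducible component of it which dominates $\Delta$. Since
$\Sigma$ is a closed cone, it contains the zero section, and its fibre $\Sigma_0$ is nonempty.

Now $\Sigma_0$ lies in the singular locus of $W$. As $W \setminus Z$ is normal,
$\Sigma_0 \setminus Z$ has dimension at most $3n-2$. All the components of $\tilde z$ are
nonzero, hence the fibres $\cV_t$ with $t \neq 0$ are smooth near $\tilde z$. By
Lemma~\ref{lemma.etale} this implies that $z \notin \Sigma$, so $\Sigma_0 \cap Z$ also has
dimension at most $3n-2$. Therefore $\dim \Sigma \le 3n-1$, and its general fibre has
codimension at least two in $\cW_t$. This completes the proof of Theorem~\ref{theorem.K3}. \qed

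\begin{thebibliography}{99}
\small

\bibitem{AFPRW} M.~Aprodu, G.~Farkas, \c{S}.~Papadima, C.~Raicu and J.~Weyman.
Koszul modules and Green's conjecture. \emph{Invent. Math.} 218 (2019), 657--720.

\bibitem{BH} H.-C.~Graf v.~Bothmer and K.~Hulek.
Geometric syzygies of elliptic normal curves and their secant varieties.
\emph{Manuscripta Math.} 113 (2004), 35--68.

\bibitem{BGL} J.~Buczy\'nski, A.~Ginensky and J.~M.~Landsberg.
Determinantal equations for secant varieties and the Eisenbud--Koh--Stillman conjecture.
\emph{J. London Math. Soc.} 88 (2013), 1--24.

\bibitem{Cascini} P.~Cascini.
Weighted Tango bundles on $\PP^n$ and their moduli spaces.
\emph{Forum Math.} 13 (2001), 251--260.

\bibitem{Choe} J.~Choe.
Quadratic equations of tangent varieties via four-way tensors of linear forms.
arXiv:2510.01908.

\bibitem{CKP} J.~Choe, S.~Kwak and J.~Park.
Syzygies of secant varieties of smooth projective curves and gonality sequences.
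arXiv:2307.03405.

\bibitem{CLPS} D.~Choi, J.~Lacini, J.~Park and J.~Sheridan.
Singularities and syzygies of secant varieties of smooth projective varieties.
arXiv:2502.19703.

\bibitem{CP} D.~Choi and J.~Park.
Effective results on projective normality of the first and second secant varieties.
arXiv:2606.30002.

\bibitem{EL} L.~Ein and R.~Lazarsfeld.
Tangent developable surfaces and the equations defining algebraic curves.
\emph{Bull. Amer. Math. Soc.} 57 (2020), 23--38.

\bibitem{ENP} L.~Ein, W.~Niu and J.~Park.
Singularities and syzygies of secant varieties of nonsingular projective curves.
\emph{Invent. Math.} 222 (2020), 615--665.

\bibitem{ES} D.~Eisenbud and F.-O.~Schreyer.
Betti numbers of graded modules and cohomology of vector bundles.
\emph{J. Amer. Math. Soc.} 22 (2009), 859--888.

\bibitem{Fisher} T.~Fisher.
The higher secant varieties of an elliptic normal curve. Preprint, 2006.

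\bibitem{Green} M.~Green.
Koszul cohomology and the geometry of projective varieties (with an appendix by M.~Green and
R.~Lazarsfeld). \emph{J. Differential Geom.} 19 (1984), 125--171.

\bibitem{Hartshorne} R.~Hartshorne.
\emph{Algebraic Geometry}. Springer, 1977.

\bibitem{Huybrechts} D.~Huybrechts.
\emph{Lectures on K3 Surfaces}. Cambridge University Press, 2016.

\bibitem{Kemeny} M.~Kemeny.
Universal secant bundles and syzygies of canonical curves.
\emph{Invent. Math.} 223 (2021), 995--1026.

\bibitem{Knutsen} A.~L.~Knutsen.
On $k$th-order embeddings of K3 surfaces and Enriques surfaces.
\emph{Manuscripta Math.} 104 (2001), 211--237.

\bibitem{Kollar} J.~Koll\'ar.
Flatness criteria. \emph{J. Algebra} 175 (1995), 715--727.

\bibitem{Lacini} J.~Lacini.
Effective syzygies of secant varieties. arXiv:2610.10880.

\bibitem{MOP} A.~Marian, D.~Oprea and R.~Pandharipande.
Segre classes and Hilbert schemes of points.
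\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017), 239--267.

\bibitem{Park} J.~Park.
Syzygies of tangent-developable surfaces and K3 carpets via secant varieties.
\emph{Algebra Number Theory} 19 (2025).

\bibitem{PS} C.~Peskine and L.~Szpiro.
Dimension projective finie et cohomologie locale.
\emph{Publ. Math. IH\'ES} 42 (1973), 47--119.

\bibitem{Tango} H.~Tango.
An example of indecomposable vector bundle of rank $n-1$ on $\PP^n$.
\emph{J. Math. Kyoto Univ.} 16 (1976), 137--141.

\bibitem{Voisin1} C.~Voisin.
Green's generic syzygy conjecture for curves of even genus lying on a K3 surface.
\emph{J. Eur. Math. Soc.} 4 (2002), 363--404.

\bibitem{Voisin2} C.~Voisin.
Green's canonical syzygy conjecture for generic curves of odd genus.
\emph{Compositio Math.} 141 (2005), 1163--1190.

\bibitem{Weyman} J.~Weyman.
\emph{Cohomology of Vector Bundles and Syzygies}. Cambridge University Press, 2003.

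\end{thebibliography}

\end{document}
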